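\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cM{\mathcal M}\def\cT{\mathcal T}\def\cD{\mathcal D}\def\cS{\mathcal S}
\def\cY{\mathcal Y}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cQ{\mathcal Q}
\def\cH{\mathcal H}\def\eps{\varepsilon}\def\m{\mathfrak m}\def\nc{\mathsf c}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Joint diffusion of two Lorentz disks]{Joint diffusion of two colliding disks in the periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

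\begin{abstract}
Two hard disks of arbitrary masses move in a planar periodic Lorentz gas with round obstacles and finite horizon, and collide elastically with each other. We prove that, for every absolutely continuous initial law, the diffusively rescaled trajectories converge to a mixture of pairs of independent Brownian motions. Pajor-Gyulai and Sz\'asz predicted this from a stochastic model. The mixing variable is the division of the energy between the disks. Its limit law is explicit and is not the microcanonical one. We also prove that this infinite measure system is ergodic, and we find the tail of the time between collisions of the disks and the limit law of their number. No rate of mixing for the interacting dynamics is used. The main tool is a bound on the divergence of stable and unstable vector fields.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Two Lorentz disks}
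In the periodic Lorentz gas a particle moves at constant speed in the plane and is reflected by a periodic array of convex obstacles. Different particles do not see each other, so they never exchange energy. The simplest mechanical model in which they do consists of two hard disks moving in the same array.

We call a collision between the disks an \emph{encounter}, a collision with an obstacle a \emph{wall collision}, and the piece of orbit between two encounters an \emph{excursion}. During an excursion the disks are two independent Lorentz particles. Each encounter changes both speeds, and hence both diffusion coefficients. Encounters become rare but never stop, and the problem is to describe their effect on the motion at large scale.

\subsection*{Previous results: one particle, and stochastic models for two}
For one particle with finite horizon, the invariance principle is due to Bunimovich, Sinai and Chernov \cite{BS,BSC} and the local limit theorem to Sz\'asz and Varj\'u \cite{SV04}. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV08} showed that the return time to the initial cell has a tail of order $1/\log t$. For infinite horizon, P\`ene and Terhesiu \cite{PT} found the order $1/\log\log t$, together with sharp error terms in the local limit theorem of \cite{SV07}. Answering a question of Sinai, the authors of \cite{DSV09} proved that the Brownian limit survives a change of finitely many obstacles.

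Two colliding disks are also a local perturbation of a periodic system, but this perturbation changes the limit. Pajor-Gyulai and Sz\'asz \cite{PGS} studied a stochastic version, with random walks in place of the disks. They proved convergence to a mixture of Gaussian laws and expected the same for the mechanical system.

The mechanical system is a billiard in a four-dimensional domain. It is only semi-dispersing, it has corners, and its invariant measure is infinite. Ergodicity of semi-dispersing billiards is known in important compact cases \cite{SC,BLPS,Sim13}, but for colliding disks in a dispersing table we know of no growth lemma, Young tower or rate of mixing. The limit theorems of Chernov and Dolgopyat \cite{CD} for two interacting particles concern a mass ratio tending to infinity. In this paper all parameters are fixed.

\subsection*{Ergodicity and the time between encounters (Theorems \ref{THMerg} and \ref{THMtail})}
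We prove that the system, taken modulo translations, is recurrent and ergodic. The duration $\tau$ of an excursion satisfies $\P(\tau>t)\sim\gamma/\log t$ with an explicit constant $\gamma$.

\subsection*{Joint diffusion (Theorem \ref{THMmain})}
Let $q_1,q_2$ be the positions, $m_1,m_2$ the masses, and $e(t)\in[0,1]$ the share of the energy carried by the first disk. Our main result is that
\[
\Big(e(T),\ \frac{q_1(T\,\cdot)}{\sqrt T},\ \frac{q_2(T\,\cdot)}{\sqrt T}\Big)\ \Longrightarrow\ \Big(\mathbf e,\ \Big(\frac{\mathbf e}{m_1}\Big)^{1/4}W_1,\ \Big(\frac{1-\mathbf e}{m_2}\Big)^{1/4}W_2\Big),
\]
where $\mathbf e$ and the Brownian motions $W_1,W_2$ are independent. Under the Liouville measure $e$ is uniform. The density of $\mathbf e$ is instead proportional to the sum of the two speeds. In particular
\[
\lim_{T\to\infty}\E\,e(T)=\frac{2\sqrt{m_1}+3\sqrt{m_2}}{5(\sqrt{m_1}+\sqrt{m_2})}.
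\]
So equipartition fails for unequal masses, although the system is ergodic: the lighter disk ends up with more energy on average.

\subsection*{Method of proof and main challenges}
Up to time $T$ there are about $\log T$ excursions, and the last one takes almost all the time. We must therefore find the energy of the first very long excursion. Its frequency in equilibrium is a question about two free particles. We answer it with standard pairs \cite{CD} and Lyapunov functions in the style of Lamperti \cite{Lam}. The difficulty is to show that this rare event is asymptotically independent of the preceding encounters.

We do not construct stable manifolds for the interacting system. We use vector fields tangent to wave fronts that are flat at a late time, and we show that their divergence, jumps included, is bounded by a fixed finite measure (Proposition \ref{PROPflux}). The summation over returns behind this bound is that of the Sinai--Chernov tail estimate \cite{SC}. Applying it to fluxes, and not to neighbourhoods of singularities, makes their Ansatz unnecessary; for planar tables the Ansatz was removed in \cite{CS}.

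The divergence bound is used twice. First, it gives ergodicity. Here the exclusion of separating hypersurfaces follows a strategy of Sim\'anyi \cite{Sim09}, and treating nearly constant rough vector fields as a perturbation is an idea familiar from \cite{DPR}. Second, through a compensated compactness argument of Murat--Tartar type \cite{Mur}, it lets us replace a function of arbitrarily many past excursions by a smooth function of the present state. The error is too large to reach time $T$ in one step. We pass instead from distance $R$ to distance $R^2$ repeatedly, and these errors are summable.

We do not treat infinite horizon, where the potential theory needed in Section \ref{sec:free} is more delicate, nor more than two disks.

\subsection*{Outline of the paper}
Section \ref{sec:model} contains the model and the main results, and Section \ref{sec:key} the two key estimates. The first estimate and Theorem \ref{THMtail} are proved in Section \ref{sec:free}. Section \ref{sec:flux} gives the divergence bound, from which we derive ergodicity in Section \ref{sec:erg} and the second estimate in Section \ref{sec:dec}. The limit theorem is proved in Section \ref{sec:main}. A distortion estimate is left to the appendix.

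\section{Model and main results}\label{sec:model}

The obstacles form a $\Z^2$-periodic, locally finite family of pairwise disjoint closed round disks in $\R^2$. Let $\cD$ be the closure of their complement and $\mathfrak a$ the area of $\cD/\Z^2$. We assume that the horizon is finite, that is, the segments contained in $\cD$ have bounded length. A particle with unit speed in $\cD$ converges, after diffusive scaling, to a Brownian motion with an invertible covariance matrix $\Sigma$ \cite{BS,BSC}.

The centres $q_1,q_2$ of the two disks move in $\cD$ with specular reflections; thus the obstacles are understood to be already enlarged by the radius of the disks. The disks have masses $m_1,m_2>0$ and collide elastically when $|q_1-q_2|=\varrho$. We assume that
\begin{equation}\label{H0}
0<2\varrho<\text{the distance between any two obstacles.}
\end{equation}
Let $M$ be the set of $(q_1,q_2,v_1,v_2)$ with $|q_1-q_2|\ge\varrho$ and $m_1|v_1|^2+m_2|v_2|^2=1$, modulo simultaneous translation of $q_1,q_2$ by $\Z^2$. Put
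\[
e=m_1|v_1|^2,\qquad s_1=|v_1|=\sqrt{e/m_1},\qquad s_2=|v_2|=\sqrt{(1-e)/m_2},
\]
and let $\theta_i$ be the direction of $v_i$. The flow $S^t$ preserves the infinite Liouville measure
\[
d\mu=d\mu_e\,de,\qquad d\mu_e=(2\pi)^{-2}\,dq_1\,dq_2\,d\theta_1\,d\theta_2 .
\]
Let $\cM\subset M$ be the set of points just after an encounter: $|q_1-q_2|=\varrho$, this distance has positive derivative, and neither disk touches an obstacle. Let $\nu_e$ be the flux of $\mu_e$ through $\cM$, and put $d\nu=d\nu_e\,de$ and $\bar\nu=\nu/\nu(\cM)$. For $x\in\cM$, let $\tau(x)$ be the time until the next encounter and $\cT x\in\cM$ the point just after it.

\begin{theo}[Recurrence and ergodicity]\label{THMerg}
Almost every orbit has infinitely many encounters in both time directions. The flow $(M,S^t,\mu)$ and the map $(\cM,\cT,\bar\nu)$ are conservative and ergodic.
\end{theo}

Define a probability measure on $[0,1]$ and a constant by
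\[
d\varpi(e)=\frac{3\,(s_1+s_2)}{2\,(m_1^{-1/2}+m_2^{-1/2})}\,de,\qquad
\gamma=\frac{4\pi\,\mathfrak a^2\sqrt{\det\Sigma}\,(m_1^{-1/2}+m_2^{-1/2})}{3\,\nu(\cM)} .
\]

\begin{theo}[Tail of the time between encounters]\label{THMtail}
For every Borel set $B\subset[0,1]$,
\[
\lim_{t\to\infty}(\log t)\;\bar\nu(\tau>t,\ e\in B)=\gamma\,\varpi(B).
\]
\end{theo}

Let $\mathcal N_T$ be the number of encounters in $[0,T]$.

\begin{theo}[Joint diffusion]\label{THMmain}
Let the initial point have any probability law that is absolutely continuous with respect to $\mu$. As $T\to\infty$,
\[
\Big(e(T),\ \frac{\gamma\,\mathcal N_T}{\log T},\ \Big(\frac{q_i(T\,\cdot)-q_i(0)}{\sqrt T}\Big)_{i=1,2}\Big)\ \Longrightarrow\ \Big(\mathbf e,\ \mathcal E,\ \big(\sqrt{s_i(\mathbf e)}\,W_i\big)_{i=1,2}\Big)
\]
in $[0,1]\times\R\times C([0,1],\R^4)$. Here $\mathbf e$ has law $\varpi$, the variable $\mathcal E$ is exponential with mean $1$, the $W_i$ are planar Brownian motions with covariance $\Sigma$, and all four are independent.
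\end{theo}

Throughout, $C$ and $c$ denote positive constants that may change from line to line.

\section{Key technical estimates}\label{sec:key}

The \emph{free flow} is the motion in which the two particles pass through each other. It preserves each $\mu_e$, extended to all pairs of positions. For $x\in\cM$, let $\mathbf q(x)$ be the free path $u\mapsto(q_1(u),q_2(u))$. It agrees with the true path until time $\tau(x)$. Put
\[
Z=\Sigma^{-1/2}(q_1-q_2),\qquad E_R=\{x\in\cM:\ |Z|\text{ reaches }R\text{ before time }\tau(x)\}.
\]
Different excursions are disjoint and $\mu_e(|Z|\le R)\le CR^2$. Hence
\begin{equation}\label{kac}
\nu_e\big(\text{the excursion spends time at least $t$ in }\{|Z|\le R\}\big)\le CR^2/t .
\end{equation}
For a Lipschitz function $\Phi:[0,1]\times C([0,1],\R^4)\to[0,1]$, write
\[
\Phi_T(x)=\Phi\Big(e,\frac{\mathbf q(T\,\cdot)-\mathbf q(0)}{\sqrt T}\Big),\qquad \bar\Phi(e)=\E\,\Phi\big(e,(\sqrt{s_1}W_1,\sqrt{s_2}W_2)\big).
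\]
The first estimate concerns only the free flow.

\begin{prop}\label{PROPfree}
Let $R$ be large and $0<\alpha<1/4$, and let $w:\cM\to[0,1]$ satisfy $\Lip w\le\exp(R^{1/20})$. The following hold uniformly in $w$.
\begin{itemize}
\item[(a)] For each $e\in(0,1)$, $\ \nu_e(E_R)\sim\pi\mathfrak a^2\sqrt{\det\Sigma}\,(s_1+s_2)/\log R$. If $\min s_i\ge(\log R)^{-5}$, then $\nu_e(E_R)\le C/\log R$.
\item[(b)] If $\min s_i\ge(\log R)^{-5}$ and $R\le R'\le R^2$, then
\[
\log R'\int_{E_{2R'}}w\,d\nu_e\ \ge\ \log R\int_{E_{R/2}}w\,d\nu_e-C\,\frac{\log\log R}{\log R}.
\]
\item[(c)] If $R=T^{1/2-\alpha}$, then $\int_{E_R}w\,(\Phi_T-\bar\Phi)\,d\nu=o(1/\log R)$.
\item[(d)] $\nu\big(\max_{u\le t}|\mathbf q(u)-\mathbf q(0)|>t^{1/2+\alpha}\big)=O(1/t)$.
\end{itemize}
\end{prop}

The speeds excluded in (a) and (b) have $\nu$-measure $O((\log R)^{-10})$.

The second estimate concerns the interacting dynamics. Let $N(x)$ be the number of wall collisions in the excursion that starts at $x$. A \emph{past function} is a function $G:\cM\to[0,1]$ of $N\circ\cT^{-1},\dots,N\circ\cT^{-n}$ for some $n$.

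\begin{prop}\label{PROPdec}
There is $C_0>1$ with the following property. Let $\eps$ be small and $\delta=\exp(-\eps^{-C_0})$. For every past function $G$ there is $w:\cM\to[0,1]$ with $\Lip w\le C/\delta$ such that
\[
\Big|\int(G-w)\,F\,d\nu\Big|\le C\eps
\]
for every $F:\cM\to[0,1]$ satisfying these two conditions:
\begin{itemize}
\item $F(x)=f(e,\mathbf q(x))$, where $f$ is continuous, depends on the path over a bounded time interval, and is $\delta^{-1/2}$-Lipschitz in the path for the uniform norm;
\item $F$ vanishes on $\{\eps<\tau\le\eps^{-2}\}$.
\end{itemize}
\end{prop}

The point is that the bound does not depend on the number $n$ of past excursions involved.

\section{Two free particles: proof of Proposition \ref{PROPfree}}\label{sec:free}

\subsection{Standard pairs}
A standard pair $\ell$ for one particle is a homogeneous unstable curve of the collision map, of length $|\ell|$, with a regular probability density. Let $\Delta_n$ be the displacement and $L_n$ the path length over $n$ collisions, and let $\bar L$ be the mean free path. We use the following facts \cite[Chapters 5 and 7]{CM}, \cite{CD}; see also \cite{DSV09}. They hold uniformly in $\ell$ for $n\ge C+|\log|\ell||^4$.
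\begin{itemize}
\item[(S1)] The $n$th image of $\ell$ is a mixture of standard pairs, in which those shorter than $\eta$ have weight at most $C\eta$. Two orbits ending in the same pair are $C\exp(-ck)$-close $k$ collisions earlier.
\item[(S2)] $\E_\ell\Delta_n=O(n^{1/4})$ and $\E_\ell[\Delta_n\otimes\Delta_n]=n\bar L\Sigma+O(n^{3/4})$. For every $\alpha>0$, the probability that $\max_{k\le n}(|\Delta_k|+|L_k-k\bar L|)$ exceeds $n^{1/2+\alpha}$ decays faster than any power of $n$.
\item[(S3)] The invariance principle holds under $\P_\ell$.
\end{itemize}

Fix $e$. A \emph{state at time $t$} is a product $\ell_1\times\ell_2$ of standard pairs in the plane, together with the times $t_i$ at which particle $i$ is on $\ell_i$. Here $s_it_i$ is a function of bounded oscillation on $\ell_i$. We choose a base point in each state, write $\bar Z$ for the value of $Z$ at its two positions, and call $|\bar Z|$ the \emph{radius}. The state is \emph{$r$-admissible} if
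\[
|\ell_i|\ge\exp(-r^{1/10})\quad\text{and}\quad s_i|t_i-t|\le r^{4/5}\qquad(i=1,2).
\]

Up to mass $O(R^{-2})$, the measure $w\nu_e$ is a mixture of states at time $0$ that are $r$-admissible for all $r\ge R^{1/2}$. Indeed, fix the positions and cut the two circles of directions into arcs of length about $\exp(-2R^{1/20})$. The density is then almost constant on each product of arcs. Each arc is a diverging wave front, and (S1) applies after $R^{1/4}$ collisions. The same decomposition holds for $\mu_e$ restricted to a pair of cells. Together with (S2), it proves (d).

\subsection{Steps and exit probabilities}
Suppose that a state is $r$-admissible, $r$ is large and $\min s_i\ge r^{-1/2}$. A \emph{step of size $r$} advances the time by $h=r^{3/2}$. It applies $\lfloor s_i(t+h-t_i)/\bar L\rfloor$ collisions to particle $i$, with $t_i$ taken at the base point, and decomposes the image by (S1). The step \emph{fails} if a new pair is shorter than $r^{-10}$ or if the maximum in (S2) exceeds $r^{0.76}$ on it. This has probability $O(r^{-10})$.

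After a step that does not fail, the state is $r'$-admissible for all $r'\ge r/10$. During such a step the true value of $Z$ stays within $Cr^{4/5}$ of $\bar Z$. Let $Y$ be the increment of $\bar Z$, set to zero on failure. The two particles are independent, so (S2) gives
\[
\E Y=O(r^{3/8}),\qquad \E[Y\otimes Y]=(s_1+s_2)\,h\,\mathrm{Id}+O(r^{9/8}),\qquad |Y|\le Cr^{0.76}.
\]
If $|\nabla^kf|\le Cr^{-k}$ within distance $r/2$ of $\bar Z$ for $k=1,2,3$, Taylor's formula yields
\begin{equation}\label{gen}
\E f(\bar Z+Y)-f(\bar Z)=\tfrac12(s_1+s_2)\,h\,\big(\Delta f(\bar Z)+O(r^{-2-1/8})\big).
\end{equation}

The \emph{adaptive chain} makes steps whose size is the current radius. The \emph{$R$-chain} makes steps of size $R$. For the $R$-chain, as long as the radius is at most $2R$, \eqref{gen} shows that
\begin{equation}\label{square}
\text{the mean increment of $|\bar Z|^2$ in one step is }(2+o(1))(s_1+s_2)\,h .
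\end{equation}
Also, by (S1), orbits in the same state of the $R$-chain at time $t$ are $R^{-10}$-close up to time $t-h$.

\begin{lem}\label{LEMexit}
Let $R_0$ be large, $R_1\ge3R_0$ and $\min s_i\ge R_0^{-1/2}$. Start the adaptive chain from an $r$-admissible state of radius $r\in(R_0,R_1)$. Let $P^\uparrow$ and $P^\downarrow$ be the probabilities that the radius leaves $(R_0,R_1)$ upwards, respectively downwards, before any failure. Then
\[
P^\uparrow\ge\frac{\log(r/R_0)-CR_0^{-1/10}}{\log(R_1/R_0)},\qquad
P^\downarrow\ge\frac{\log(R_1/r)}{\log(R_1/R_0)}-CR_0^{-1/10}.
\]
\end{lem}

\begin{proof}
Consider the radial functions
\[
f^\uparrow=\log\frac r{R_0}+r^{-1/10}-R_0^{-1/10},\qquad
f^\downarrow=\frac{\log(R_1/r)}{\log(R_1/R_0)}+r^{-1/10}-R_1^{-1/10}.
\]
Both have Laplacian $r^{-2-1/10}/100$. By \eqref{gen}, their mean increments are at least $cr^{-3/5}$. This remains true if they are set to zero on failure, which costs $O(r^{-10}\log r)$. So the chain stops almost surely, and both functions are bounded submartingales until then. The function $f^\uparrow$ is nonpositive at a downward exit and at most $\log(R_1/R_0)+CR_1^{-1/5}$ at an upward one. The function $f^\downarrow$ is nonpositive at an upward exit and at most $1+CR_0^{-1/10}$ at a downward one. Optional stopping gives both bounds.
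\end{proof}

\subsection{Reaching contact}

\begin{lem}\label{LEMhit}
Let $e\in(0,1)$. For the free flow, $\liminf_{u\to\pm\infty}|q_1(u)-q_2(u)|=0$ almost everywhere for $\mu_e$. For fixed $r$, the probability that $|q_1-q_2|$ stays above $\varrho$ for a time $t$ tends to zero as $t\to\infty$, uniformly over the $r$-admissible states of radius at most $r$.
\end{lem}

\begin{proof}
The product of the two billiard flows on the torus is mixing, and $q_1-q_2$ satisfies the central limit theorem. By \cite{Conze,Schmidt}, the free flow is conservative. Hence the two lower limits $d^\pm$ agree almost everywhere with the infimum $d$ over the whole orbit.

Fix the initial point of the second particle. As functions of the first, $d^+$ is constant on stable manifolds, $d^-$ is constant on unstable manifolds, and both are Lipschitz along the flow. The set where they agree along a whole orbit of the first particle therefore has full measure. Almost every point is a corner of arbitrarily small loops of stable and unstable manifolds with all four corners in this set. These loops close up after nonzero time shifts that tend to zero \cite[\S6.11]{CM}. So $d$ is invariant under the flow of the first particle. That flow is ergodic \cite{Lenci}, and thus $d=0$.

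For the second claim, slide each particle along its local stable manifold and shift its clock by a small independent uniform amount. We can do this so that the positions change by less than $\varrho/4$ at all later times. The stable lamination is absolutely continuous, and points with short stable manifolds have uniformly small weight \cite[Chapter 5]{CM}. So, apart from probability $\alpha$, the new law has support and $\mu_e$-density bounded in terms of $r$, $e$ and $\alpha$. Now apply the first claim.
\end{proof}

Call an excursion \emph{clean} if, both at its start and when it first re-enters the shell $\{|q_1-q_2|\le\varrho+R^{-8}\}$, the normal relative speed and the distances to the obstacles are at least $R^{-2}$. Since flux is preserved, the other excursions have $\nu_e$-measure $O(R^{-2})$. On a clean excursion, the free orbit reaches $|q_1-q_2|=\varrho-R^{-8}$ within time $CR^{-6}$ after re-entering the shell. Hence the orbits that start at the same positions and follow it within $R^{-10}$ have their next encounter at the same time, up to an error less than $1$.

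\subsection{Proof of (a)}
Let $\sigma_R$ be the exit time from $\{|q_1-q_2|>\varrho,\ |Z|<R\}$, and put $V(R)=\int\min(\sigma_R,R^3)\,d\nu_e$. We compute $V(R)$ in two ways.

By time reversal, $V(R)$ is the $\mu_e$-measure of the points of this region that reach contact before reaching $|Z|=R$ and before time $R^3$. Start from a pair of cells with $|Z|\approx r\in[R^{1/2},R]$. By \eqref{square}, the time restriction changes the probability of this event by $O(1/R)$. The bound on $P^\uparrow$, with radii $R^\alpha$ and $R+R^{5/6}$, shows that the probability is at most
\[
\frac{\log(R/r)+o(1)}{(1-\alpha)\log R}.
\]
This is uniform for $\min s_i\ge(\log R)^{-5}$.

For the lower bound, fix $e$. The bound on $P^\downarrow$, with radii $R^\alpha$ and $R-R^{5/6}$, shows that the chain first descends to $R^\alpha$ with at least the displayed probability, for another $o(1)$. From there it descends to a large fixed $R_0$ before reaching $R/2$ with probability at least $1-2\alpha$. By Lemma \ref{LEMhit} it then reaches contact before $|Z|=R$ with probability $1-o(1)$.

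At large scale $Z$ has density $\mathfrak a^2\sqrt{\det\Sigma}$ under $\mu_e$, and $\int_{|z|<R}\log(R/|z|)\,dz=\pi R^2/2$. As $\alpha$ is arbitrary,
\begin{equation}\label{VR}
V(R)\sim\mathfrak a^2\sqrt{\det\Sigma}\,\frac{\pi R^2}{2\log R},
\end{equation}
and $V(R)\le CR^2/\log R$ uniformly in the stated range of speeds.

Next run the $R$-chain from $\nu_e$. Stop it at the first time $t$ at which a step fails, or $t\ge R^3$, or the base orbit has $\sigma_R\le t-h$. For a clean excursion without failure,
\[
\min(\sigma_{R-1},R^3)-1\le t\le\min(\sigma_{R+1},R^3)+3h .
\]
The final radius is $R+O(R^{4/5})$ if the base orbit left through $|Z|=R$, and $O(R^{4/5})$ if it reached contact. The remaining case has measure $O(1/R)$ by \eqref{kac}. Optional stopping in \eqref{square} gives
\begin{align*}
R^2\nu_e(E_{R+1})&\le(2+o(1))(s_1+s_2)V(R+1)+O(R^{9/5}),\\
R^2\nu_e(E_{R-1})&\ge(2-o(1))(s_1+s_2)V(R-1)-O(R^{9/5}).
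\end{align*}
With \eqref{VR}, this proves (a). \qed

\subsection{Proof of (b) and (c)}
Run the $R$-chain from $w\nu_e$ until its radius first exceeds $R/4$. Call the final state \emph{successful} if this happens before time $R^{2+\alpha}$, without failure, and none of its orbits has had an encounter so far. The successful states are contained in $E_{R/5}$. By \eqref{kac} and the property of clean excursions, they cover $E_{R/2}$ up to measure $O(R^{-\alpha})$.

From a successful state, apply Lemma \ref{LEMexit} with $R_0=(\log R)^{10}$ and $R_1=3R'$. The conditional probability of $E_{2R'}$ is at least $(\log R-C\log\log R)/\log R'$. Together with the upper bound in (a), this gives (b).

For (c), part (a) lets us restrict $e$ to a compact subset of $(0,1)$. It also gives $\nu(E_{R/5}\setminus E_R)=o(1/\log R)$, so we may replace $E_R$ by the union of the successful states. By (d), outside a negligible set the displacement up to time $R^{2+\alpha}$ is at most $R^{1+\alpha}=o(\sqrt T)$. On each successful state, (S3) shows that the expectation of $\Phi_T$ is then $\bar\Phi(e)+o(1)$. \qed

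\begin{proof}[Proof of Theorem \ref{THMtail}]
By (d) and \eqref{kac},
\begin{equation}\label{sandwich}
E_{t^{1/2+\alpha}}\subset\{\tau>t\}\subset E_{t^{1/2-\alpha}}
\end{equation}
up to sets whose measure is a negative power of $t$. Integrate (a) over $e\in B$ and let $\alpha\to0$.
\end{proof}

\section{Stable vector fields and their divergence}\label{sec:flux}

\subsection{Jacobi fields}
Give $\R^4$ the inner product of the kinetic energy. The system becomes a billiard in a domain $Q$ bounded by round cylinders $\{|P(q-a)|=r\}$, where $P$ is the orthogonal projection onto a plane. We let the speed vary and work on $\hat M=Q\times\{1/2<|v|<2\}$ with Lebesgue measure $\lambda$. By \eqref{H0}, the inner normals at any boundary point lie in an open half-space. Hence the number of collisions in unit time is bounded \cite{BFK}.

A collision is \emph{singular} if it is tangential, or if it is an encounter that coincides with a wall collision. Simultaneous wall collisions of the two disks commute and are not singular. An orbit segment is \emph{regular} if it has no singular collision. Over bounded times the dynamics is semialgebraic, and we use the basic properties of semialgebraic sets \cite{BCR}.

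Along a regular orbit a tangent vector evolves as a \emph{Jacobi field} $(z,\dot z)$, with $\dot z$ constant between collisions. At a collision let $n$ be the unit normal, $\mathsf R$ the reflection, $v$ the incoming velocity and $\nc=-v\cdot n$ the normal speed. Put $\hat z=z+(z\cdot n)v/\nc$. The collision time and the normal vary by $\delta t=z\cdot n/\nc$ and $\delta n=P\hat z/r$, and
\begin{equation}\label{jump}
(z,\dot z)\mapsto\big(\mathsf Rz,\ \mathsf R(\dot z+\Theta z)\big),\qquad \Theta z\cdot y=\frac{2\nc}r\,P\hat z\cdot P\hat y .
\end{equation}
Thus $0\le\Theta\le C/\nc$, and $\Theta z=0$ exactly when $Pz$ is parallel to $Pv$. It follows that $|z|$ is convex in time. The increment of $z\cdot\dot z$ over an interval is the \emph{energy} $\int|\dot z|^2+\sum\Theta z\cdot z$. The form $\omega(p,z)=\dot p\cdot z-p\cdot\dot z$ is conserved.

If $|z|$ is nonincreasing on $[0,K]$, then $\int_0^Ku|\dot z(u)|^2du\le|z(0)|^2/2$, because $(|z|^2/2)''\ge|\dot z|^2$. If the same holds for $p$, we average $\omega$ with weight $2u/K^2$ and get
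\begin{equation}\label{omega}
|\omega(p,z)|\le2|p(0)|\,|z(0)|/K .
\end{equation}

The fields with $\dot z(t)=0$ have nonincreasing norm on $[0,t]$ and satisfy $\dot z(0)=-B_t^+z(0)$. Here $B_t^+$ is symmetric, and $B_t^+\xi\cdot\xi$ is the least energy on $[0,t]$ of a field with $z(0)=\xi$. So $B_t^+\ge0$ increases with $t$, annihilates $v$, and is bounded by the inverse of the time to the first collision. By \eqref{omega} it has a limit $B^+$ with
\begin{equation}\label{Bconv}
\|B^+-B_K^+\|\le2/K .
\end{equation}
Reversing time defines $B_t^-$ and $B^-$, with $\dot z(0)=B_t^-z(0)$.

Let $\cS^+$ be the set of points whose forward orbit is not regular, and $\cS^-$ its time reversal. Each is a countable union of analytic semialgebraic manifolds of dimension at most $7$. Consider a piece of $\cS^+$ of dimension $7$ at its first singular time. Its tangent space is spanned by $(v,0)$ and by vectors tangent to the set of singular collisions. The position components of all these vectors lie in one hyperplane: for a tangency it is $n^\perp$, and the corners have codimension at least two. So the conormal of the piece is $\omega(p,\cdot)$, where $p$ vanishes at the singular time. In particular,
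\begin{equation}\label{align}
|p|\text{ decreases until the singular time, and }\ p\cdot\dot p<0\ \text{ on }\cS^+ .
\end{equation}

\subsection{The divergence bound}
Fix $\cY=\{|q_1-q_2|\le R_*\}$ with $R_*>\varrho$; constants may depend on $R_*$. Let $U\subset\hat M$ be an open semialgebraic set whose configurations lie in $\cY$, at distance at least $\eps$ from $\partial Q$. For $x\in U$, let $\Lambda(u)$ be the time that the orbit spends in $U$ during $[0,u]$.

Let $\xi:U\to\R^4$ be smooth and semialgebraic, with $|\xi|\le1$ and $|\nabla\xi|\le1/\eps$. Let $\Omega_t\subset U$ be the open set of points that are regular on $[0,t]$ and have no collision at time $t$. On $\Omega_t$ define
\[
X_t=(\xi,-B_t^+\xi),
\]
and write $z$ for the corresponding Jacobi field. The field $X_t$ is bounded and semialgebraic. So it has integrable derivatives, and it has one-sided limits $X_t^\pm$ on $U\setminus\Omega_t$ outside a set of dimension $6$. With $\mathbf n$ the unit normal and $\cH^7$ the area, put
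\[
\mathfrak d_t=|\dv X_t|\,\lambda+\sum_\pm|X_t^\pm\cdot\mathbf n|\,\cH^7|_{U\setminus\Omega_t}.
\]
The second term is the weak limit of $|X_t\chi_\eta|\,\lambda$ as $\eta\to0$, where $\chi_\eta=\min(1,\dist(\cdot,U\setminus\Omega_t)/\eta)$.

Fix $\kappa\in(0,1]$ and let $D\ge1$. A point of $\Omega_t$, or a one-sided boundary point, is \emph{$D$-tame} if
\[
|z(u)|\le D\,W(u),\qquad W(u)=\exp(-\kappa\Lambda(u)),
\]
up to time $t$ or the first singular time. One-sided limits of $D$-tame points are $D$-tame. Let $\mathfrak d_t^D$ be the restriction of $\mathfrak d_t$ to the $D$-tame points.

\begin{lem}\label{LEMtame}
Let $\beta\le1\le K$, and suppose that $B_K^++B_K^-\ge\beta$ on $v^\perp$ at all points of $U$ where these matrices are defined. If $\xi\perp v$ and $\kappa=c\beta/K$, then all points are $D$-tame, for an absolute constant $D$.
\end{lem}

\begin{proof}
The field $z$ stays orthogonal to $v$. Suppose that the orbit is in $U$ at time $u$, with $[u-K-1,u+K]\subset[0,t]$. The energy of $z$ on $[u-K,u+K]$ is at least $\beta|z(u)|^2$, so $-z\cdot\dot z\ge\beta|z(u)|^2$ before time $u-K$. Hence
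\[
|z(u-K-1)|^2\ge(1+2\beta)\,|z(u+K)|^2 .
\]
Any interval $[0,u']$ contains at least $c\Lambda(u')/K-C$ disjoint windows of this kind.
\end{proof}

\begin{prop}\label{PROPflux}
There is a measure $\m$ on $U$, of mass at most $C\eps^{-C}/\kappa$ and absolutely continuous with respect to $\lambda+\cH^7|_{\cS^+}$, such that
\[
\frac1T\int_0^T\mathfrak d_t^D\,dt\le D\,\m\qquad\text{for all }T,D\ge1 .
\]
The same holds for the free flow, and in reversed time.
\end{prop}

\begin{proof}
The main issue is that the wall collisions far from contact have infinite total measure. We first show that their effect decays exponentially.

For a phase point $y$, let $\Delta(y)$ be the least time in which its free orbit reaches $\cY$, forwards or backwards. Let $\zeta_i$ be the component of $z_i$ orthogonal to $v_i$. Between encounters it is a Jacobi field of the planar dispersing billiard. If $\zeta_i\dot\zeta_i\le0$ at time $u$, then $|\zeta_i|$ grows backwards, exponentially in the path length. Otherwise it grows forwards in the same way, and $\dot\zeta_i$ cannot vanish before the next encounter. Since $|z|$ is nonincreasing, in both cases
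\begin{equation}\label{transv}
|\zeta_i(u)|\le C\exp(-cs_i\Delta)\,|z(u-\Delta)|,\qquad\Delta=\Delta(S^ux).
\end{equation}
Note that $W(u-\Delta)=W(u)$. If we translate one particle by the vectors of $\Z^2$, at most $C(1+d)$ of the resulting points have $\Delta\le d$. Therefore
\begin{equation}\label{cells}
\text{the sum of $\exp(-cs_i\Delta)$ over these translates is at most }C/s_i .
\end{equation}

Denote the collisions of an orbit by $x_k$ and their times by $t_k$. Put $b(x_k)=\sum_{|t_j-t_k|\le1}1/\nc_j$. Define a function on collisions by
\[
g=b^{3/2}\,1_{\{\Delta\le2\}}+\nc^{-1}\exp(-cs_i\Delta),
\]
where the second term is present at wall collisions of disk $i$. The invariant measure $\hat\nu$ of the collision map has density $\nc$. So $\nc^{-3/2}$ is locally integrable, and so is $b^{3/2}$, since $b$ has boundedly many terms. By \eqref{cells}, the second term has integral at most $C\int dv_i/s_i$. Hence $\int g\,d\hat\nu<\infty$.

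Changing variables from $x$ to the pair $(y,u)=(x_k,t_k)$ gives
\begin{equation}\label{returns}
\begin{aligned}
\int_U\sum_kg(x_k)W(t_k)^{1/2}d\lambda
&=\int g(y)\int_0^\infty1_U(S^{-u}y)\exp\Big(-\frac\kappa2\int_0^u1_U(S^{-u'}y)\,du'\Big)du\,d\hat\nu\\
&\le\frac2\kappa\int g\,d\hat\nu .
\end{aligned}
\end{equation}
We now bound the three parts of $\mathfrak d_t^D$.

\emph{The smooth part.} Lemma \ref{LEMdist} in the appendix shows that, at almost every $D$-tame point,
\begin{equation}\label{smooth}
|\dv X_t|\le C\eps^{-C}D\Big(1+\sum_kg(x_k)W(t_k)^{1/2}\Big).
\end{equation}
The right side does not depend on $t$, and it is integrable by \eqref{returns}.

\emph{The part on $\cS^+$.} Parametrize $\cS^+$ by the first singular collision $y$ and its time $u$. Flux is preserved by the flow, so we compute it at $y$, where it depends only on $z(u)$ and not on $\dot z(u)$. The singular encounters form a bounded semialgebraic set of dimension $6$. For them the flux is at most $C|z(u)|\,du\,d\cH^6(y)$.

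For a tangency of disk $i$, use as coordinates the arclength $l$ on the obstacle, the speed $s_i$, and the position and velocity $(q_j,v_j)$ of the other disk. The flux is then at most $Cs_i^2|\zeta_i(u)|\,du\,dl\,ds_i\,dq_j\,dv_j$. The bound \eqref{transv} passes to one-sided limits, because the free flow is continuous in position and so $\Delta$ is lower semicontinuous. By \eqref{cells}, in all cases the flux is at most $DW(u)\,du\,d\sigma(y)$ for a fixed finite measure $\sigma$. As in \eqref{returns}, the total over $U$ is at most $D\kappa^{-1}\int d\sigma$.

\emph{Collisions at time $t$.} By the coarea formula, the integral of this part over $t\in[0,T]$ is absolutely continuous. Its density is the sum, over $t_k\le T$ and over both sides, of $|\delta t_k|$ computed for $X_{t_k}^\pm$. At an encounter $|\delta t_k|\le|z|/\nc$. At a wall collision $|\delta t_k|\le C(|z|/s_i+|\zeta_i|/\nc)$. By \eqref{transv}, all these terms except $|z|/s_i$ are at most $CDg(x_k)W(t_k)$.

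The same is true of $|z|/s_i$ at the first wall collision of disk $i$ after time $0$ or after an encounter, since there $s_i\Delta\le C$. Each other wall collision of disk $i$ ends a flight of duration at least $c/s_i$, so the remaining terms add up to at most $CT$. After division by $T$, the density is bounded by the right side of \eqref{smooth}.
\end{proof}

\begin{cor}\label{CORweak}
Suppose that all points are $D$-tame. Let $f_t:\Omega_t\to[0,1]$ be locally Lipschitz, with $X_tf_t$ uniformly bounded for large $t$. Suppose that $f_t\to f$ and $\limsup_t|X_tf_t|\le L$ almost everywhere. Then $X=(\xi,-B^+\xi)$ satisfies
\begin{equation}\label{weak}
\Big|\int f\,X\psi\,d\lambda\Big|\le\int|\psi|\,(D\,d\m+L\,d\lambda),\qquad\psi\in C_c^\infty(U).
\end{equation}
If all orbits from $U$ are regular on $[0,K]$, the singular part of $D\m$ can here be replaced by its minimum with $(4/K)\cH^7|_{\cS^+}$.
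\end{cor}

\begin{proof}
Integration by parts with the cutoff $\chi_\eta$ gives
\[
\Big|\int f_t\,X_t\psi\,d\lambda\Big|\le\int|\psi|\,(d\mathfrak d_t+|X_tf_t|\,d\lambda).
\]
Average over $t$ and let $T\to\infty$. For the last claim, \eqref{omega} and \eqref{align} give $|X_t^\pm\cdot\mathbf n|\le2/K$ on $\cS^+$.
\end{proof}

\section{Ergodicity: proof of Theorem \ref{THMerg}}\label{sec:erg}

By Lemma \ref{LEMhit}, almost every point has an encounter in its future and in its past. So the flow is a suspension over the finite measure system $(\cM,\cT,\nu)$, and it is conservative.

Let $I$ be the indicator function of an invariant set, extended to $\hat M$ so as not to depend on $|v|$. We must show that $I$ is constant almost everywhere. A point is \emph{sufficient} if its whole orbit is regular and $B_K^++B_K^-$ is positive definite on $v^\perp$ for some $K$.

\begin{lem}\label{LEMlocal}
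The function $I$ is almost everywhere constant near every sufficient interior point $x_0$.
\end{lem}

\begin{proof}
Take $K$ large, and let $U$ be a small ball about $x_0$ whose orbits are regular on $[-K,K]$. For $\xi\perp v$, all points are tame by Lemma \ref{LEMtame}. Let $\phi\in C_c^\infty(U)$ be nonnegative and bounded below on a smaller ball, in which we work. For a smooth $h:U\to[0,1]$, put
\[
f_t=\int_0^t(h\phi)\circ S^u\,du\Big/\int_0^t\phi\circ S^u\,du .
\]
We have $|\dot z|\le C|z|$ while the orbit is in $U$, and $\int_0^t1_U|z|\,du\le D/\kappa$. Hence $X_tf_t\to0$ boundedly. By Hopf's ratio ergodic theorem, $f_t$ converges to the conditional expectation of $h$, for the measure $\phi\lambda$, given the invariant sets. Letting $h\to I$, we obtain \eqref{weak} for $f=I$ and $L=0$.

The same holds for the fields $(\xi,B^-\xi)$. For $(v,0)$ and $(0,v)$ it holds with a multiple of $\lambda$ as the measure. By sufficiency, eight of these fields form a basis at $x_0$. By \eqref{Bconv}, they are within $C/K$ of constant vectors when $U$ is small. So for every vector field $\Psi$ with compact support,
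\[
\Big|\int I\,\dv\Psi\,d\lambda\Big|\le\frac CK\int|\nabla\Psi|\,d\lambda+\int|\Psi|\,d\m' .
\]
Here $\m'$ is finite, its singular part is at most $(C/K)\cH^7|_{\cS^+\cup\cS^-}$, and $C$ does not depend on $K$.

Let $I_r(x)$ be the mean of $I$ on the ball $\cB=\cB(x,r)$. Bogovskii's formula \cite[\S III.3]{Galdi} gives a field $\Psi$ vanishing on $\partial\cB$ with $\dv\Psi=I-I_r(x)$, $\|\Psi\|_\infty\le Cr$ and $\|\nabla\Psi\|_1\le Cr^8$. For large $K$ it follows that
\begin{equation}\label{threshold}
I_r(x)\in[\tfrac14,\tfrac34]\quad\Longrightarrow\quad\m'(\cB(x,r))\ge c_0r^7,
\end{equation}
with $c_0>0$ independent of $K$.

Given $\eta>0$, write $\m'=\m_1+\m_2$, where $\m_2$ has mass at most $\eta$, and $\m_1$ consists of a bounded density and a singular part carried by finitely many disjoint compact subsets of smooth hypersurfaces. If $K$ was chosen large enough, then $\m_1(\cB(x,r))\le c_0r^7/2$ for all $x$ and all small $r$. By \eqref{threshold} and the Vitali covering lemma, the set $\{I_r\in[\frac14,\frac34]\}$ has measure at most $C\eta r$.

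The function $I_r$ is $(C/r)$-Lipschitz. So its truncation to $[\frac14,\frac34]$ has total variation at most $C\eta$. Letting $r\to0$ and then $\eta\to0$ shows that $I$ has zero variation.
\end{proof}

Let $\mathcal W\subset\hat M$ be the open set of interior points whose last collision is a regular encounter.

\begin{lem}\label{LEMwall}
There is no ball in $\mathcal W$ divided by an analytic hypersurface $J$ with $I=1$ almost everywhere on one side and $I=0$ almost everywhere on the other.
\end{lem}

\begin{proof}
Suppose that $J$ exists. Its images along regular orbits have the same property. Let $\omega(p,\cdot)$ be its conormal.

\emph{Step 1: we may assume $p\cdot\dot p>0$.} Suppose that $\dot p=0$ on $J$. Then locally $J=\{v\in V\}$, where $V$ is a conical hypersurface of $\R^4$ with normal $p$. By \eqref{align}, the next collision is regular on an open part of $J$, and it is a wall collision. Let $P_1$ and $P_2$ be the projections for the last encounter and for this collision.

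Identify $\R^4$ with $\mathbb C^2$. If $\Theta p=0$ at both collisions throughout this part of $J$, then the vector fields $iP_1v$ and $iP_2v$ are tangent to $V$. Now $P_1,P_2$ project onto distinct non-orthogonal complex lines, so $iP_1,iP_2$ generate $\mathfrak u(2)$. Then $V$ is tangent to every direction along the spheres and to the radial direction, which is impossible.

So $\dot p\ne0$ somewhere, possibly after moving $J$ across one collision. Then $p\cdot\dot p$ is strictly increasing along that flight. Reversing time if necessary, we find a ball $U_0$ centred at $x_0\in J$, divided by $J$, with $p\cdot\dot p\ge c$ on $J\cap U_0$ for the unit conormal.

\emph{Step 2: orbits on $J$ do not keep returning.} By \eqref{align}, almost every point of $J\cap U_0$ has a regular future. Since $S^t$ preserves volume, it multiplies the area of $J$ by the growth factor of the conormal, which is at least $ct$. An image of $J$ can meet $U_0$ only inside $J$.

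Let $U\Subset U'\Subset U_0$ be concentric balls, and let $h$ be so small that orbits from $U'$ stay in $U_0$ for time $h$. The $n$th return map of $S^h$ to $U_0$ is injective and multiplies area by at least $cnh$. So the points of $J\cap U_0$ that return $n$ times have area $O(1/n)$. Hence there are $t_0$ and a set $J_0\subset J$ of positive area, as close to $x_0$ as we like, whose forward orbits are regular and avoid $U'$ after time $t_0$.

\emph{Step 3: thickening $J_0$.} On $U$ take $\xi=p(x_0)/|p(x_0)|$. At $x_0$ we have $\omega(p,X_t)=\dot p\cdot\xi+p\cdot B_t^+\xi\ge\dot p\cdot\xi>0$. As $B_t^+$ is bounded and nonnegative, a defining function of $J$ increases at a definite rate along $X_t$ near $x_0$, uniformly in $t$.

Follow the integral curves of $X_t$ from $J_0$, for parameter $\sigma\le\delta$ or until they leave $\Omega_t$. Let $\Gamma_t$ be the set that they sweep out. At any time $u\le t$, the position varies along such a curve by at most $\delta$. If one of its points is then in $U$, the velocity varies by at most $C\delta$. So for small $\delta$ the points of $\Gamma_t$ avoid $U$ during $[t_0,t]$. This has two consequences. These points are $D$-tame with $\kappa=1$ and $D=\exp(t_0)$, and $\lambda(\Gamma_t)\to0$ by conservativity.

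The Jacobian $j$ of the parametrization of $\Gamma_t$ satisfies $\partial_\sigma j=j\,\dv X_t$. Integrate $\partial_\sigma[(1-\sigma/\delta)\chi_\eta\,j]$ along the curves and let $\eta\to0$. For almost every $t$ this gives
\[
c\,\cH^7(J_0)\le\lambda(\Gamma_t)/\delta+\mathfrak d_t^D\big(\dist(\cdot,J)\le C\delta\big).
\]
Averaging over $t$ and using Proposition \ref{PROPflux}, we get $c\,\cH^7(J_0)\le D\,\m(\dist(\cdot,J)\le C\delta)$. But $\m(J)=0$ by \eqref{align}. This is a contradiction for small $\delta$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{THMerg}]
We first show that the points of $\mathcal W$ that are not sufficient lie in a countable union of semialgebraic sets of dimension at most $7$. Take a point with a regular orbit and $v_1\wedge v_2\neq0$. We must show that a Jacobi field $z$ of zero energy is a multiple of $v$.

If both disks hit a wall before the next encounter, then $z_i=\alpha_iv_i$. The last encounter makes $z_1-z_2$ parallel to $v_1-v_2$, so $\alpha_1=\alpha_2$.

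Otherwise exactly one disk, say the first, hits walls before the next encounter. Let $v_1'$ be its velocity just before that encounter. After subtracting a multiple of $v$ we have $z_1=0$. Then $z_2$ is parallel to both $v_2-v_1$ and $v_2-v_1'$, so $z=0$ unless these two vectors are parallel. They cannot be parallel on an open set: varying $v_2$ would force $v_1'=v_1$ there, whereas $v_1'$ varies with $q_1$.

Let $\mathcal F$ be the relatively closed set of points of $\mathcal W$ near which $I$ is not almost everywhere constant. Suppose that it is not empty. By Lemma \ref{LEMlocal}, Baire's theorem and stratification, there is a ball centred on $\mathcal F$ in which $\mathcal F$ lies in an analytic hypersurface dividing the ball in two. The function $I$ is constant on each side, and by Lemma \ref{LEMwall} the two constants agree. This is a contradiction, so $\mathcal F$ is empty.

Finally, $\mathcal W$ is connected. Indeed, by \eqref{H0} the circle of radius $\varrho$ about $q_1$ meets at most one obstacle, so the possible contact positions $q_2$ form an arc or the whole circle. The outgoing velocities also form a connected set. Almost every orbit meets $\mathcal W$, so $I$ is constant almost everywhere.
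\end{proof}

\section{Smoothing the past: proof of Proposition \ref{PROPdec}}\label{sec:dec}

The function $G$ is constant along unstable directions of the true flow, and $F$ varies slowly along stable directions of the free flow. We show that together these directions span the phase space. So the fast oscillations of $G$ and of $F$ are almost orthogonal.

\subsection{A flow box}
Let $\cM_\eps\subset\cM$ be the set on which $|v_1\wedge v_2|$ and the normal speed exceed $\eps$, both disks are further than $C\eps$ from the obstacles, and $\tau>\eps^{-2}$. Outside $\cM_\eps$, the function $F$ vanishes except on a set of measure $O(\eps)$. Put
\[
U=\{(q+uv,\ a v):\ (q,v)\in\cM_\eps,\ \eps<u<2\eps,\ \tfrac12<a<2\}.
\]
Its configurations are at distance at least $c\eps^2$ from $\partial Q$. On $U$, the measure $\lambda$ is a constant multiple of $a^3\,da\,du\,d\nu$. Extend $F$ and $G$ to $U$ independently of $u$ and $a$, and by zero outside $U$.

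Let $\Pi$ be the Gaussian smoothing operator on $\R^8$ with multiplier $\exp(-\delta^2|k|^2)$. Define $w(q,v)$ as the average of $\Pi G(q+uv,av)$ for the measure $a^3\,da\,du$. Then $0\le w\le1$ and $\Lip w\le C/\delta$. It remains to prove that
\begin{equation}\label{goal}
\Big|\int F\,(G-\Pi G)\,d\lambda\Big|\le C\eps^2 .
\end{equation}

\subsection{Eight vector fields}
On $U$ both speeds are at least $c\eps$. So both disks hit a wall within time $C/\eps$, before the next encounter. These two collisions give energy at least $c\eps(\zeta_1^2+\zeta_2^2)$. The last encounter gives energy at least $c\eps\,((z_1-z_2)\wedge(v_1-v_2))^2$. Since $|v_1\wedge v_2|\ge c\eps$, we obtain
\begin{equation}\label{span}
B_{C/\eps}^++B_{C/\eps}^-\ge\eps^C\quad\text{and}\quad B^{\rm free}+B^-\ge\eps^C\qquad\text{on }v^\perp,
\end{equation}
where $B^{\rm free}$ is the matrix $B^+$ of the free flow.

For $F$ we use the two time shifts, which move $q_i$ along $v_i$, and the two fields $(\xi,-B^{\rm free}\xi)$ in which $\xi$ moves $q_i$ orthogonally to $v_i$. They span the graph of $-B^{\rm free}$. They preserve $e$, so we may assume $f$ smooth in $e$. They change the free path at rate at most $\eps^{-C}$ in the uniform norm, so the derivatives of $F$ along them are at most $L=\eps^{-C}\delta^{-1/2}$. For the last two fields $|z(u)|\le C\exp(-c\eps u)$, so all points are tame. Thus $F$ satisfies \eqref{weak} for all four fields.

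For $G$ we use $(0,v)$ and three fields $(\xi,B^-\xi)$, with $\xi$ running over an orthonormal frame of $v^\perp$. All points are tame by \eqref{span} and Lemma \ref{LEMtame}. Apply Corollary \ref{CORweak} in reversed time, with $f_t=G$ where the excursions that determine $G$ are completed within time $t$, and $f_t=0$ elsewhere. These functions are locally constant. Thus $G$ satisfies \eqref{weak} for its four fields.

In all eight cases we may use one measure $\m$, of mass at most $\eps^{-C}$, which does not depend on $F$ or $G$. By \eqref{span}, the eight fields form a basis whose matrix and inverse matrix have norm at most $\eps^{-C}$.

\subsection{Freezing the fields}
Let $K=\eps^{-C_0/2}$, so that $\delta=\exp(-K^2)$. Take a partition $\sum\chi^2=1$, where the smooth functions $\chi$ are supported in balls $\cB$ of radius $\delta^{1/2}$ with bounded overlap, and $|\nabla\chi|\le C\delta^{-1/2}$. Call $\cB$ \emph{good} if it lies in $U$ and the eight fields are within $C/K$ of constant vectors $a_1,\dots,a_8$ on it.

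The balls that meet $U$ and are not good have total measure $O(1/K)$. Indeed, by invariance of $\lambda$, outside a set of this measure the true and free orbits stay $K^{-C}$ away from singular collisions during $[-K,K]$, and have no collision within $K^{-C}$ of the times $\pm K$. We may also require that no inequality defining $U$ is within $K^{-C}$ of equality. Such an orbit has at most $CK$ collisions. So the flow is regular on a neighbourhood of radius $K^{-CK}$, with first and second derivatives at most $K^{CK}$. Since $K^{CK}\delta^{1/2}\le1/K$, the claim follows from \eqref{Bconv}.

On a good ball let $h_j=\chi F$ or $\chi G$, according to the function to which $a_j$ belongs. Applying \eqref{weak} to $\chi\psi$ gives
\begin{equation}\label{frozen}
\Big|\int h_j\,a_j\cdot\nabla\psi\,d\lambda\Big|\le\frac CK\int_{\cB}|\nabla\psi|\,d\lambda+\big(C\m(\cB)+\eps^{-C}\delta^{-1/2}\lambda(\cB)\big)\|\psi\|_\infty .
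\end{equation}
By mollification this holds for all bounded $\psi\in H^1$. Write $1-\Pi=\sum_j(a_j\cdot\nabla)\mathsf K_j$, where $\mathsf K_j$ has the multiplier
\[
\frac{-i\,(a_j\cdot k)\,\big(1-\exp(-\delta^2|k|^2)\big)}{\sum_l(a_l\cdot k)^2}.
\]
The operator $\nabla\mathsf K_j$ has norm at most $\eps^{-C}$ on $L^2$. The kernel of $\mathsf K_j$ is bounded by $\eps^{-C}\min(|x|^{-7},\delta^2|x|^{-9})$, so its $L^1$ norm is at most $\eps^{-C}\delta$.

Expand $\int\chi F\,(1-\Pi)(\chi G)\,d\lambda$ accordingly. In the $j$th term apply \eqref{frozen}, with $\psi$ equal to $\mathsf K_j$ applied to the one of $\chi F,\chi G$ that is not $h_j$. This gives
\[
\Big|\int\chi F\,(1-\Pi)(\chi G)\,d\lambda\Big|\le\eps^{-C}\big((K^{-1}+\delta^{1/2})\lambda(\cB)+\delta\,\m(\cB)\big).
\]
Also $\|\Pi(\chi G)-\chi\Pi G\|_\infty\le C\delta^{1/2}$. Summing over the balls bounds the left side of \eqref{goal} by $\eps^{-C}/K$. The exponent $C$ does not depend on $C_0$, so \eqref{goal} holds when $C_0$ is large. \qed

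\section{Joint diffusion: proof of Theorem \ref{THMmain}}\label{sec:main}

For a continuous $\phi:[0,1]\to[0,1]$ and a past function $G$, put
\[
H_R(G)=\log R\int_{E_R}G\,\phi(e)\,d\bar\nu .
\]
By Proposition \ref{PROPfree}(a), $H_R(1)\to\frac\gamma2\varpi(\phi)$. The next lemma reduces the rare event $E_R$ to an event of fixed positive probability.

\begin{lem}\label{LEMcauchy}
As $R,R'\to\infty$, $\ \sup_G|H_{R'}(G)-H_R(G)|\to0$.
\end{lem}

\begin{proof}
First let $R\le R'\le R^2$. Take $\eps=(\log R)^{-3}$, and let $w$ be given by Proposition \ref{PROPdec}. Then $\Lip w\le\exp(R^{1/20})$ for large $R$.

For $r\in[R/2,R^2]$, let $\mathcal P_r$ be the set of paths that reach $|Z|=r$ at a time $u\le r^3$ and satisfy $|q_1-q_2|>\varrho$ on $[\eps,u]$. Put
\[
F_r(x)=\min\big(1,\ r^9\dist(\mathbf q(x),\mathcal P_r^c)\big).
\]
The function $\phi(e)F_r$ satisfies the conditions of Proposition \ref{PROPdec}. By \eqref{kac} and the property of clean excursions,
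\begin{equation}\label{FR}
1_{E_{2r}}\le F_r\le1_{E_r}\qquad\text{outside a set of measure }O(\eps).
\end{equation}
Using $F_{R'}$ and $F_{R/2}$, we get
\[
\int_{E_{R'}}G\phi\,d\nu\ge\int_{E_{2R'}}w\phi\,d\nu-C\eps,\qquad
\int_{E_{R/2}}w\phi\,d\nu\ge\int_{E_R}G\phi\,d\nu-C\eps .
\]
Proposition \ref{PROPfree}(b) now gives
\[
H_{R'}(G)\ge H_R(G)-C\,\frac{\log\log R}{\log R}.
\]
These errors are summable along $R,R^2,R^4,\dots$, so the inequality holds for all $R'\ge R$, with a larger $C$. Apply it to $1-G$ as well, and use the convergence of $H_R(1)$.
\end{proof}

\subsection{The first long excursion}
Fix $\alpha\in(0,1/4)$, and put
\[
R=T^{1/2-\alpha},\qquad\cA=\{N>R^2\},\qquad p=\bar\nu(\cA).
\]
The horizon is finite and the faster disk has speed at least $c$, so $cN-C\le\tau\le C(N+1)$. By \eqref{sandwich} and Proposition \ref{PROPfree}(a), we have $p\sim\gamma/(2\log R)$. Moreover the sets $\cA$, $E_R$ and $E_{2R}$ differ by sets of measure $o(p)$.

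Let $G_j$ be the indicator of the event that none of $\cT^{-1}x,\dots,\cT^{-j}x$ lies in $\cA$, with $G_0=1$. It is a past function. We claim that, uniformly in $j$,
\begin{equation}\label{indep}
\int_{\cA}G_j\,\Phi_T\,d\bar\nu=p\,\big(\varpi(\bar\Phi)\,\bar\nu(G_j)+o(1)\big).
\end{equation}

Apply Proposition \ref{PROPdec} to $F_R\Phi_T$ and to $F_R\bar\Phi$. With \eqref{FR} and Proposition \ref{PROPfree}(c), this replaces $\Phi_T$ by $\bar\Phi$ in \eqref{indep} at a cost $o(p)$. What remains is $H_R(G_j)/\log R$ with $\phi=\bar\Phi$. By Lemma \ref{LEMcauchy}, $H_R(G_j)$ is uniformly close to $H_{R_1}(G_j)$ for a large fixed $R_1$.

Now $\|G_j-G_j\circ\cT\|_1\le2p\to0$. So for a fixed bounded $f$ and fixed $n$, the integral $\int fG_j\,d\bar\nu$ changes by $o(1)$ when $f$ is replaced by $\frac1n\sum_{k<n}f\circ\cT^k$. By Theorem \ref{THMerg} and the mean ergodic theorem, $\int fG_j\,d\bar\nu=\bar\nu(f)\bar\nu(G_j)+o(1)$ uniformly in $j$. Taking $f=(\log R_1)\bar\Phi\,1_{E_{R_1}}$ and then letting $R_1\to\infty$ proves \eqref{indep}.

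Let $k(x)\ge0$ be the first index with $\cT^kx\in\cA$. We conclude by the usual argument for hitting times \cite{HSV}. By invariance, $\bar\nu(G_j)=\bar\nu(k\ge j)$ and $\int_{\cA}G_j\,d\bar\nu=\bar\nu(k=j)$. With $\Phi=1$, \eqref{indep} gives $\bar\nu(G_{j+1})=(1-p)\bar\nu(G_j)+o(p)$. Hence $\bar\nu(G_j)=(1-p)^j+o(1)$ uniformly in $j$. For every $a>0$, therefore,
\begin{equation}\label{joint}
\int_{\{pk\le a\}}\Phi_T\circ\cT^k\,d\bar\nu=\sum_{0\le j\le a/p}\int_{\cA}G_j\,\Phi_T\,d\bar\nu\ \longrightarrow\ (1-\exp(-a))\,\varpi(\bar\Phi).
\end{equation}
So $pk$, the energy share of the first long excursion, and the rescaled free path that starts with this excursion converge jointly to the limit in Theorem \ref{THMmain}.

\subsection{From the long excursion to the true orbit}
Start from $\bar\nu$. With probability tending to one, $k\le(\log T)^2$. Each excursion before the long one lasts at most $CR^2$. By Proposition \ref{PROPfree}(d) and invariance, with probability tending to one each of them moves the disks by at most $R^{1+\alpha}$. So the long excursion starts before time $T^{1-\alpha}$, and the displacement until then is $o(\sqrt T)$.

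By Theorem \ref{THMtail}, $\bar\nu(\cA\cap\{\tau\le2T\})=(2\alpha+o(1))\,p$. The probability that the long excursion lasts at most $2T$ is therefore at most $\exp(-a)+2a\alpha+o(1)$, for every $a$. If it lasts longer, then $e(T)$ is its energy share, $\mathcal N_T=k+1$, and the true path follows its free path up to time $2T$. Finally, $p\sim\gamma/((1-2\alpha)\log T)$. Letting $\alpha\to0$ in \eqref{joint} proves the theorem for the initial law $\bar\nu$. It also shows that, with probability tending to one, there is no encounter in $[T/2,2T]$.

Consequently, replacing $x$ by $\cT x$ changes the random variables of the theorem by amounts that tend to zero in probability. By the mean ergodic theorem, used as above, the same limit holds for every initial law absolutely continuous with respect to $\bar\nu$; this is Eagleson's argument \cite{Eag}. For an initial law absolutely continuous with respect to $\mu$, the first encounter happens in finite time and has such a law. \qed

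\appendix
\section{The distortion estimate}

We keep the notation of Section \ref{sec:flux}, and write $\lesssim$ for an inequality up to a factor $C\eps^{-C}$.

\begin{lem}\label{LEMdist}
Inequality \eqref{smooth} holds at almost every $D$-tame point.
\end{lem}

\begin{proof}
Let $\mathcal J=|\det(\partial v(t)/\partial v(0))|$. In the local coordinates $(q(0),v(t))$, the measure $\lambda$ has density $\mathcal J^{-1}$ and $X_t=(\xi,0)$. So $|\dv X_t|\lesssim1+|X_t\log\mathcal J|$. The matrix $DS^t$ is a product of flight and collision matrices. We add up the contributions of the individual factors to $X_t\log\mathcal J$, writing $\delta$ for the derivative along $X_t$.

Consider a factor $\mathsf C$ at time $u$. Just before it, the Jacobi fields with $y(0)=0$ satisfy $\dot y=Ay$, where $A\ge1/u$. Just after it, those with $\dot y(t)=0$ satisfy $\dot y=-By$, where $B\ge0$. Up to a factor that does not involve $\mathsf C$,
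\begin{equation}\label{block}
\mathcal J=\Big|\det\Big[(B\ \ 1)\,\mathsf C\binom1A\Big]\Big| .
\end{equation}
Put $\cQ=-z\cdot\dot z$ just before time $u$. Since $|z|$ is convex and $|z(0)|\le1$,
\begin{equation}\label{Qu}
u\,\cQ\le|z(u)| .
\end{equation}

For each maximal interval $(a,a'')\subset(0,t)$ of length greater than $2$ spent outside $\cY$, choose $u_0\in(a,a+1)$ and $u_1\in(a''-1,a'')$ at distance at least $c$ from all collision times. If $a''=t$, take $u_1=t$ instead. We call $[u_0,u_1]$ a \emph{core}, and keep its endpoints fixed when differentiating. Collisions outside the cores have $\Delta\le2$.

\emph{A collision outside the cores.} Replace $B$ by $\mathsf RB\mathsf R$, and put $H=A+\Theta+B$ and $\delta\mathsf R=\mathsf R\Omega$. The matrix $\Omega$ is antisymmetric, with $\|\Omega\|\le C|\delta n|$. By \eqref{block}, the variations of $\Theta$, of $\mathsf R$ and of the collision time contribute
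\begin{equation}\label{trace}
\tr H^{-1}\big(\delta\Theta+[B,\Omega]+\delta t\,(\Theta A-B\Theta)\big).
\end{equation}
We evaluate the trace on the columns $y$ of $H^{-1/2}$. Write $\|y\|_\Theta^2=\Theta y\cdot y$. Then
\[
Ay\cdot y+\|y\|_\Theta^2+By\cdot y=1,\qquad|y|^2\le u .
\]
Since $u\ge c\eps$, \eqref{Qu} gives $\cQ^{1/2}(1+|y|)\lesssim|z|^{1/2}$.

A bound $A\le1/s+\beta$ becomes $A\le1/(s+s')+\beta$ after a flight of duration $s'$, and a collision adds $\Theta$. Looking back one unit of time, we get $\|A\|\lesssim b$. Similarly $\|B\|+\|\Theta\|\lesssim b$. From $\dot z=-(B+\Theta)z$ and \eqref{jump},
\[
\|z\|_\Theta\le\cQ^{1/2},\qquad|\dot z|+|\delta n|\lesssim(b\cQ)^{1/2},\qquad|P\hat y|+|Ay|+|By|\lesssim b^{1/2}.
\]
For any vectors $y',y''$, we have $\|y''\|_\Theta\le C\nc^{-1/2}|Pv|\,|y''|$ and $|Pv|\,|y'\cdot n|/\nc\le|y'|+|P\hat y'|$. Hence
\begin{equation}\label{oblique}
\frac{|y'\cdot n|}{\nc}\,\|y''\|_\Theta\lesssim b^{1/2}\big(|y'|+b^{1/2}\|y'\|_\Theta\big)|y''| .
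\end{equation}
Differentiating \eqref{jump}, with $\delta\nc=-\dot z\cdot n-v\cdot\delta n$, gives
\[
\delta\Theta\,y\cdot y=\frac{\delta\nc}{\nc}\|y\|_\Theta^2+2\,\frac{y\cdot n}{\nc}\,\Theta y\cdot\dot z+\frac4r(Pv\cdot P\hat y)(P\hat y\cdot\delta n).
\]
The first and third terms are $\lesssim b^{3/2}\cQ^{1/2}$. By \eqref{oblique}, the second is $\lesssim b(|y|+b^{1/2})\cQ^{1/2}$. The commutator in \eqref{trace} contributes at most $2|By|\,\|\Omega\|\,|y|\lesssim b\,\cQ^{1/2}|y|$. For the last term, apply \eqref{oblique} with $y'=z$ and $y''=Ay$ or $By$; it is $\lesssim b(|z|+b^{1/2}\cQ^{1/2})$. So \eqref{trace} is $\lesssim b^{3/2}|z|^{1/2}\le D\,g\,W^{1/2}$ in absolute value.

\emph{A core.} Here the derivative of the flow is a direct sum over the two disks. A disk with no wall collision in the core contributes nothing. For another disk, of speed $s$, use the frame formed by the direction of its velocity and the normal direction, carried along by the reflections. The longitudinal components evolve by a fixed free flight matrix. The pair $(\zeta,\dot\zeta/s)$ evolves by a product of matrices
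\[
\begin{pmatrix}1&l_j\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\vartheta_j&1\end{pmatrix},\qquad\vartheta_j=\frac{2}{r_j\cos\varphi_j},
\]
where the $l_j$ are the flight lengths, the $\varphi_j$ the collision angles and the $r_j$ the radii of the obstacles.

At $u_0$ and $u_1$, the frame rotates and $\log s$ varies at rate at most $C|\dot z|/s$. If $u_1=t$, this rate is zero there. Otherwise $\|A\|+\|B\|\lesssim1$ at these times. By \eqref{block}, the contributions have the form $\tr H^{-1}[B,\Omega]$ and $\delta(\log s)\tr H^{-1}P'A$, with $H=A+B$ and $P'$ a projection. By \eqref{Qu} they are $\lesssim|z|^{1/2}/s$.

Changing one $l_j$ or $\vartheta_j$ is a perturbation of rank one, so the determinant in $\mathcal J$ is an affine function of it. This function has no positive zero. Indeed, every factor is monotone for $y\cdot\dot y$, so a vector with $y(0)=0$ and $\dot y(t)=0$ is left unchanged by every triangular factor and must vanish. Hence these parameters contribute at most $\sum_j(|\delta l_j|/l_j+|\delta\vartheta_j|/\vartheta_j)$. If $u_1=t$, the last flight does not affect $\mathcal J$ and is omitted.

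The $j$th collision point moves at rate $|\zeta(t_j)|/\cos\varphi_j$. Complete flights have length at least $c$, and the two end flights have length at least $cs$. Since $\nc_j$ is a constant multiple of $s\cos\varphi_j$,
\[
\sum_j\frac{|\delta l_j|}{l_j}\lesssim\frac{|z(u_0)|}s+\sum_j\frac{|\zeta(t_j)|}{\nc_j}.
\]
Also $|\delta\vartheta_j|/\vartheta_j\le|\delta\varphi_j|/\cos\varphi_j\le C\max|\dot\zeta|/\nc_j$, where the maximum is over the two adjacent flights. On a complete flight, $|\dot\zeta|$ is at most $C$ times the larger end value of $|\zeta|$. On an end flight, $|\dot\zeta|\lesssim|z|$, and $s\Delta\le C$ at the adjacent collision.

The weight $W$ is constant on $(a,a'')$. By \eqref{transv}, the terms attached to the $j$th collision are therefore $\lesssim D\,g(x_j)\,W(t_j)^{1/2}$. The remaining terms are $\lesssim|z(u_0)|^{1/2}/s$. They are covered by the first wall collision of this disk in the core, where $g\ge c/s$. Summing all contributions proves \eqref{smooth}.
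\end{proof}

\end{document}
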